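\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\lr}{\leftrightarrow}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The one-arm exponent and crossing probabilities of critical percolation in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study critical bond percolation on $\Z^d$, $d\geq3$, under an assumption on the two-point function alone. If this function is of order $|x|^{-a}$ with $a<2$, as predicted for $d=3$ and $d=4$, we prove that an annulus with radii $m$ and $n$ is crossed with probability of order $(m/n)^{a/2}$. It follows that critical crossing probabilities are bounded away from one, which is the postulate of Borgs, Chayes, Kesten and Spencer. We also determine the volume growth of incipient infinite clusters. In three dimensions we show that if the exponent $\eta$ exists, then so does the one-arm exponent $\rho$, and the hyperscaling relation $d\rho=\delta+1$ holds. The proofs combine a switching identity for Bernoulli percolation with a martingale argument that rules out long thin clusters.
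\end{abstract}

\section{Introduction}

\subsection{The model}

Give the nearest-neighbour edges of $\Z^d$ independent weights, uniform on $[0,1]$. The edges of weight less than $p$ form a Bernoulli percolation configuration, and we write $p_c$ for the critical value. \emph{Invasion percolation} grows a cluster from the origin by repeatedly adding the boundary edge of least weight. No parameter is tuned, and yet the invaded region is expected to look like a large critical cluster. The standard facts on percolation used below can be found in \cite{Grimmett}.

In the plane this picture is well established \cite{Jarai,pond}. Damron and Sapozhnikov \cite{DS} found the tails of the volumes of all the ponds of the invasion, and showed that the number of outlets within distance $2^n$ is of order $n$. Their arguments start from two properties of the critical model. If $B(n)=[-n,n]^d$, $\cC(0)$ is the cluster of the origin and $\pi_n$ is the probability that $\cC(0)$ reaches $\partial B(n)$, these are
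\begin{equation}\label{eq:planar}
\PP(B(n)\lr\partial B(2n))\leq1-c
\qquad\text{and}\qquad
\PP(|\cC(0)|\geq n^d\pi_n)\asymp\pi_n .
\end{equation}
The same properties underlie Kesten's incipient infinite cluster (IIC) \cite{KestenIIC} and his scaling relations \cite{Kesten}. For $d=2$ they come from the Russo--Seymour--Welsh theorem.

Both are expected to hold for $d<6$. Borgs, Chayes, Kesten and Spencer \cite{BCKS} took the boundedness of crossing probabilities as a postulate and deduced hyperscaling relations from it. Aizenman \cite{Aizenman} showed that the postulate fails in high dimensions. Basu and Sapozhnikov \cite{BS} constructed the IIC under a quasi-multiplicativity assumption of a similar kind. The absence of an infinite critical cluster in $\Z^3$ was obtained only recently (see \cite{OAI}), and it gives no bound on crossings at a fixed aspect ratio.

It is natural to ask how much follows from the two-point function. For $d>6$, Kozma and Nachmias \cite{KN} proved that decay like $|x|^{2-d}$ implies $\pi_n\asymp n^{-2}$; see also \cite{PS}. Below six dimensions, decay like $|x|^{-a}$ should imply $\pi_n\asymp n^{-a/2}$. The lower bound is immediate. For the upper bound, Cerf's method \cite{Cerf} gives some polynomial decay, with a loss in the exponent (see \cite[Section~10.1]{Ising}). Hutchcroft \cite{H1} proved a one-sided hyperscaling inequality, and noted that the relations were open for $2<d\leq6$ even if all the exponents are assumed to exist. Sharp results are known for other models: cluster volumes in long-range percolation \cite{H2}, and the one-arm probability for the metric graph Gaussian free field \cite{CD,DPR}.

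The obstacle is that the two-point function weighs clusters by their volume. It does not see long thin clusters, and these might dominate $\pi_n$ and cross every annulus. In this paper we exclude this possibility when $a<2$, and so derive \eqref{eq:planar} from the two-point function.

\subsection{Notation}

For $x\in\Z^d$, $|x|$ is the maximum norm and $\langle x\rangle=\max(|x|,1)$. Let $B(x,n)=\{y:|y-x|\leq n\}$, $\partial B(x,n)=\{y:|y-x|=n\}$, $B(n)=B(0,n)$ and $Ann(m,n)=B(n)\setminus B(m)$.

A path is \emph{off} a vertex set $S$ if none of its vertices is in $S$. For a vertex set $T$, the cluster $\cC^S(T)$ is the graph formed by all open paths off $S$ that start in $T$. It is empty if $T\subset S$. We identify a cluster with its vertex set where convenient. We write $\tau^S(x,y)$ and $\tau^S(x,y,z)$ for the probability that the listed vertices are all connected off $S$. The superscript is dropped when $S=\emptyset$. A set $S$ \emph{cuts} $x$ from $y$ if $x\lr y$ but they are not connected off $S$.

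On $\Z^d$ and its subgraphs, percolation always has parameter $p_c=p_c(\Z^d)$. We put
\[
\pi_n=\PP(0\lr\partial B(n)),\qquad \pi(m,n)=\PP(B(m)\lr\partial B(n)).
\]
Given $a>0$, let
\[
D=d-\frac a2,\qquad \delta=\frac{2d-a}{a},\qquad\text{so that}\quad \frac D\delta=\frac a2 .
\]
The symbol $\asymp$ means that the ratio of the two sides is bounded above and below by positive constants. The constants $c$ and $C$ are positive and finite, and may change from line to line.

\subsection{Main results}

The first three theorems are proved under the hypothesis
\begin{equation}\label{eq:hyp}
d\geq3,\qquad 0<a<2,\qquad \tau(0,x)\asymp\langle x\rangle^{-a}.
\end{equation}

\subsubsection{Arm probabilities}

\begin{theorem}\label{thmArm}
Assume \eqref{eq:hyp}. Then, for $1\leq m\leq n$,
\[
\pi_n\asymp n^{-a/2}\qquad\text{and}\qquad \pi(m,n)\asymp(m/n)^{a/2}.
\]
\end{theorem}

\begin{remark}
In the usual notation $a=d-2+\eta$. Numerical estimates give $a\approx0.95$ for $d=3$ and $a\approx1.9$ for $d=4$. We do not prove \eqref{eq:hyp}; as in \cite{KN}, the two-point estimate is the input.
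\end{remark}

\begin{remark}
Large clusters have codimension $a/2$. The condition $a<2$ says that this is less than the dimension of any path. It is expected to fail for $d=5$, and our argument does not cover that case.
\end{remark}

\subsubsection{Crossing probabilities}

\begin{theorem}\label{thmCross}
Assume \eqref{eq:hyp}. There is $c>0$ such that $\pi(n,2n)\leq1-c$ for all $n\geq1$. For every $k\geq1$ there is $c_k>0$ such that, for all $n\geq1$, the box $[0,n]\times[0,kn]^{d-1}$ is crossed in the first direction with probability at most $1-c_k$.
\end{theorem}

\begin{corollary}\label{corInv}
Assume \eqref{eq:hyp}.
\begin{enumerate}
\item The number of edge-disjoint open paths from $B(n)$ to $\partial B(2n)$ has an exponential tail, uniformly in $n$.
\item With probability one, for all large $n$, every path from the origin to $\partial B(2^n)$ contains at least $cn$ edges of weight greater than $p_c$. In particular this holds for every such path in the invasion cluster.
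\end{enumerate}
\end{corollary}

\begin{remark}
To extend the results of \cite{DS} on ponds and outlets to three dimensions, one also needs estimates slightly above $p_c$. We do not address those here.
\end{remark}

\subsubsection{Volumes of incipient infinite clusters}

\begin{theorem}\label{thmVol}
Assume \eqref{eq:hyp}. Then $\PP(|\cC(0)|\geq n^d\pi_n)\asymp\pi_n$. Moreover, for $1\leq n\leq n'$ and $\varepsilon>0$,
\begin{align*}
\E\big[\,|\cC(0)\cap B(n)|\ \big|\ 0\lr\partial B(n')\big]&\leq Cn^D,\\
\PP\big(|\cC(0)\cap B(n)|\leq\varepsilon n^D\ \big|\ 0\lr\partial B(n')\big)&\leq C\exp(-c\varepsilon^{-1/D}).
\end{align*}
\end{theorem}

Letting $n'\to\infty$, we see that every subsequential limit in Kesten's construction of the IIC has volume growth $n^D\asymp n^d\pi_n$.

\subsubsection{Critical exponents}

\begin{theorem}\label{thmExp}
Suppose that $\tau(0,x)=|x|^{-a+o(1)}$ as $|x|\to\infty$, where either $d=3$ and $a>0$, or $d\geq4$ and $0<a<2$. Then
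\[
\pi_n=n^{-a/2+o(1)}\qquad\text{and}\qquad\PP(|\cC(0)|\geq n)=n^{-1/\delta+o(1)}.
\]
Thus the exponent $\rho$ defined by $\pi_n=n^{-1/\rho+o(1)}$ exists, and $d\rho=\delta+1$.
\end{theorem}

\subsection{Structure of the paper}

Section~\ref{secPre} contains preliminary results. In Section~\ref{secSwitch} we prove the switching identity and the gluing estimates that follow from it. In Section~\ref{secHeavy} we use them to bound cluster volumes, and we state Proposition~\ref{propXi}, which says that long clusters are heavy. Section~\ref{secCont} shows that a cluster which is heavy at scale $r$ becomes heavy at scale $R$ with probability at least about $(r/R)^{a/2}$, however it was explored. A long path offers so many such chances that it cannot stay thin. This gives Proposition~\ref{propXi} in Section~\ref{secXi}, and the theorems follow in Section~\ref{secEnd}.

\section{Preliminary results}\label{secPre}

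Besides the FKG and BK inequalities, we use the following facts.

\begin{enumerate}
\item (Gladkov \cite[Theorem~1.1]{Gladkov}) On any locally finite graph, with any edge probabilities,
\begin{equation}\label{eq:Gl}
\tau(x,y,z)^2\leq8\,\tau(x,y)\tau(y,z)\tau(z,x).
\end{equation}

\item Let $\cC'(z)$ be the cluster of $z$ in an independent configuration. Then
\begin{equation}\label{eq:cut}
\PP(\cC'(z)\text{ cuts }x\text{ from }y)=\tau(x,y,z).
\end{equation}
Indeed, conditioning on $\cC(z)$ shows that $\PP(x\lr y,\ x\not\lr z)=\PP(x\lr y\text{ off }\cC'(z))$.

\item (The ghost field; see \cite{AB}.) Mark each vertex of $\Z^d$ independently with probability $1-e^{-h}$, and let $\mathcal G$ be the union of the clusters of marked vertices. Given $\mathcal G$, the remaining configuration is percolation on $\Z^d\setminus\mathcal G$. Given that the cluster of a finite set is a finite unmarked graph $H$, the set $\mathcal G$ has the law of the corresponding set for $\Z^d\setminus H$. This is stochastically smaller than its unconditional law. We write
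\[
M(h)=\PP(0\in\mathcal G)=\E[1-e^{-h|\cC(0)|}],\qquad \chi_h=M'(h)=\E|\cC(0)\setminus\mathcal G|.
\]
\end{enumerate}

We also need a form of the John--Nirenberg inequality.

\begin{lemma}\label{lemJN}
Let $(M_t)_{t=0}^m$ be a martingale in a filtration that reveals at most one edge of a critical configuration at each step. Let $\sigma$ be a stopping time, and suppose that $\E[\,|M_m-M_t|\mid\cF_t]\leq v$ on $\{t<\sigma\}$. Then, for $y\geq0$,
\[
\PP\Big(\max_{t\leq\sigma}M_t\geq M_0+yv\Big)\leq2e^{-cy}.
\]
\end{lemma}

\begin{proof}
Put $t_0=0$, and let $t_{k+1}$ be the first $t\in(t_k,\sigma]$ with $M_t\geq M_{t_k}+2v$. By Doob's inequality, $t_k$ exists with probability at most $2^{-k}$. For $t<\sigma$ we have $|M_{t+1}-M_t|\leq v/\min(p_c,1-p_c)$. Hence the maximum is at most $M_0+Ckv$ if $t_k$ does not exist.
\end{proof}

\section{A switching identity}\label{secSwitch}

In this section the graph is finite and the edge probabilities $p_e\in[0,1]$ are arbitrary. Unprimed clusters and connections refer to a configuration $\omega$, and primed ones to independent copies. Exchanging parts of two independent configurations is the method of \cite{GZ,Gladkov}, and resampling one cluster off another is used in \cite{BHK}. The identity below plays the part that the switching lemma plays for the Ising model.

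For disjoint vertex sets $K$ and $A$, let $q(K,A)$ be the product of $1-p_e$ over the edges between them. If $K\supset T$ is a graph disjoint from $A$, then
\begin{equation}\label{eq:q}
\PP(\cC(T)=K)=\PP(\cC^A(T)=K)\,q(K,A).
\end{equation}

\subsection{The identity}

Fix a vertex $x$. For vertex sets $T$ and $T'$ put
\begin{equation}\label{eq:KAL}
A=\cC'(T'),\qquad K=\cC^A(x),\qquad L=\cC^K(T).
\end{equation}
Let $Q_{T,T'}$ be the law of $(K,A,L)$ restricted to the event $\{x\lr T,\ K\cap T=\emptyset\}$.

\begin{lemma}\label{lemSwitch}
For all graphs $K$, $A$ and $L$, we have $Q_{T,T'}(K,A,L)=Q_{T',T}(K,L,A)$.
\end{lemma}

\begin{proof}
If $K$ is empty, both sides equal $\PP(\cC(T')=A)\,\PP(\cC(T)=L)\,1\{x\in A\cap L\}$. Otherwise we may assume that $K$ is disjoint from $A\supset T'$ and from $L\supset T$, since if not both sides vanish. Every open edge leaving $K$ ends in $A$, and the edges of $\omega$ between $K$ and $A$ are not involved in determining $(K,A,L)$. We have $x\lr T$ exactly when one of the edges between $K$ and $A\cap L$ is open. So the left side is
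\[
\PP(\cC(T')=A)\,\PP(\cC^A(x)=K)\,\PP(\cC^K(T)=L)\,(1-q(K,A\cap L)).
\]
By \eqref{eq:q}, the product of the first two factors is $\PP(\cC(x)=K)\,\PP(\cC^K(T')=A)$. The resulting expression is symmetric.
\end{proof}

We record two consequences. Take $T=T'=\{z\}$. On $\{x\lr z\}$ the triples $(K,A,L)$ and $(K,L,A)$ have the same law. Hence, for any family $\mathcal A$ of graphs,
\begin{equation}\label{eq:first}
\PP(x\lr z,\ L\in\mathcal A)=\tau(x,z)\,\PP(\cC(z)\in\mathcal A).
\end{equation}
Next take $T'=\{z\}$ and any $T$. Since $Q_{T,\{z\}}(z\in L)=Q_{\{z\},T}(z\in A)$,
\begin{equation}\label{eq:set}
\PP(x\lr T,\ K\cap T=\emptyset,\ z\lr T\text{ off }K)=\tau(x,z)\,\PP(z\lr T).
\end{equation}

We say that a configuration and a vertex set $U$ \emph{satisfy} $J^S(x,z,y)$ if
\[
x\lr z\qquad\text{and}\qquad z\lr y\text{ off }S\cup\cC^U(x).
\]
This property is preserved when $U$ is enlarged. When we use $J^S(x,z,y)$ as an event, we mean $U=\cC'(z)$. Define
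\[
\mu^S_{xy}(z)=\PP(J^S(x,z,y)\mid\omega).
\]
By \eqref{eq:first}, $\E\mu^S_{xy}(z)=\tau(x,z)\tau^S(z,y)$. Since $\mu^S_{xy}$ vanishes unless $x\lr y$, it behaves like the local time of a path from $x$ to $y$.

\begin{lemma}\label{lemExtra}
For any vertices $x,y,z,v$ and any set $S$, with $T=T'=\{z\}$ in \eqref{eq:KAL},
\begin{align}
\PP(x\lr z,\ A\text{ cuts }x\text{ from }y)&\leq2\,\tau(x,z)\tau(z,y),\label{eq:two}\\
\PP(J^S(x,z,y),\ v\in\cC(x)\setminus L)&\leq2\,\tau(x,z,v)\tau^S(z,y).\label{eq:extra}
\end{align}
\end{lemma}

\begin{proof}
On the event in \eqref{eq:two}, the clusters $\cC^A(x)$ and $\cC^A(y)$ are disjoint. If one of them is empty, then $J(x,z,y)$ or $J(y,z,x)$ occurs. If not, follow an open path from $z$ until it first meets one of them. Again one of these two events occurs. This proves \eqref{eq:two}.

For \eqref{eq:extra}, exchanging $A$ and $L$ gives
\begin{equation}\label{eq:KA}
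\PP(J^S(x,z,y),\ v\in K\cup A)\leq\tau(x,z,v)\tau^S(z,y).
\end{equation}
Now suppose that $J^S(x,z,y)$ occurs and $v\in\cC(x)\setminus(K\cup A\cup L)$. The cluster $K_v=\cC^A(v)$ is disjoint from $K$, and therefore also from $L$. So $L_v=\cC^{K_v}(z)$ contains $K$, $L$ and the open edges between them. It follows that the configuration $L_v$ and the set $A$ satisfy $J^S(x,z,y)$.

Apply Lemma~\ref{lemSwitch} with $v$ in place of $x$ to exchange $A$ and $L_v$. The probability of this case is then at most the probability that $v\in\cC(z)$ and that the configuration $A$ and the set $L_v$ satisfy $J^S(x,z,y)$. Enlarge $L_v$ to $\cC(z)$ and interchange the names of $\omega$ and $\omega'$. We obtain the bound $\PP(J^S(x,z,y),\ v\in A)$, to which \eqref{eq:KA} applies.
\end{proof}

\subsection{Two independent clusters}

The next lemma lets us deal with two independent clusters one at a time. Fix a vertex set $A$ and vertices $x,z$. Put
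\[
U=\cC'(z),\qquad K=\cC^{A\cup U}(x),\qquad K_0=\cC^A(x),
\]
and let $U_0$ be the cluster of $z$ off $K_0$ in $\omega'$. Let $\tilde\omega$ be obtained from $\omega$ by closing all edges between $K$ and the complement of $K\cup A$.

\begin{lemma}\label{lemDec}
For every function $\Phi\geq0$,
\[
\E[\Phi(K,\tilde\omega,U);\,K\neq\emptyset]\leq\E[\Phi(K_0,\omega,U_0);\,K_0\neq\emptyset,\ z\notin K_0].
\]
\end{lemma}

\begin{proof}
Let $H\ni x$ and $V\ni z$ be disjoint graphs. By \eqref{eq:q},
\begin{align*}
\PP(K=H,U=V)&=\PP(\cC^{A\cup V}(x)=H)\,q(H,V)\,\PP(\cC^H(z)=V)\\
&\leq\PP(\cC^{A}(x)=H)\,\PP(\cC^H(z)=V)=\PP(K_0=H,U_0=V).
\end{align*}
The law of $\tilde\omega$ given the first event is the law of $\omega$ given the last.
\end{proof}

We now prove an analogue of Kac's second moment formula.

\begin{proposition}\label{propKac}
Let $S=\emptyset$ or $S=\{x\}$. For any vertices $y,z_1,z_2$,
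\[
\E[\mu^S_{xy}(z_1)\mu^S_{xy}(z_2)]\leq12\,\tau(z_1,z_2)\big(\tau(x,z_1)\tau^S(z_2,y)+\tau(x,z_2)\tau^S(z_1,y)\big).
\]
\end{proposition}

\begin{proof}
Let $A_1$ and $A_2$ be the clusters of $z_1$ and $z_2$ in two further independent configurations. The left side is the probability that $(\omega,A_i)$ satisfies $J^S(x,z_i,y)$ for $i=1,2$. On this event put $K=\cC^{A_1\cup A_2}(x)$. Since $K\subset\cC^{A_i}(x)$, the vertices $z_1,z_2,y$ are connected off $K\cup S$. For at least one $i$, either $x\in A_i$, or an open edge joins $K$ to a vertex of $A_i\cap\cC^K(y)$. Let $I_i$ be the probability of this case. By symmetry it suffices to bound $I_1$.

Condition on $A_1$. For a set $H$, a configuration and a set $U$, let $F$ be the property that $J^{H\cup S}(x,z_2,y)$ is satisfied and that $z_1\lr z_2$ off $H\cup S$. If $x\in A_1$, then $F$ holds for $(\emptyset,\omega,A_2)$. Otherwise it holds for $(K,\tilde\omega,A_2)$, where $\tilde\omega$ is defined with $A=A_1$. Indeed, $\tilde\omega\leq\omega$, the two agree off $K$, and the open edge into $A_1\cap\cC^K(y)$ is retained.

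Let $K_0=\cC^{A_1}(x)$, and let $\PP^*$ be the law of $\omega$ given $A_1$ and $K_0$. This is again a Bernoulli percolation, in which some edge probabilities have been changed to $0$ or $1$. It agrees with $\PP$ off $K_0$. By Lemma~\ref{lemDec} and the monotonicity of $F$ in $U$,
\[
I_1\leq\E[\PP^*(F);\,z_2\notin K_0],
\]
where now $H=K_0$ and $U$ is the cluster of $z_2$ in an independent sample from $\PP^*$.

Work under $\PP^*$, and put $K_*=\cC^U(x)$ and $L=\cC^{K_*}(z_2)$. If $K_*$ is empty, then $L$ is the whole cluster of $z_2$. If not, then $K_0\cup S\subset K_*$, because $K_0$ is surely connected to $x$ in both samples. In either case, $F\cap\{z_1\in L\}$ implies that $z_1,z_2,y$ are connected within $L$ off $K_0\cup S$. We use \eqref{eq:first} when $z_1\in L$ and \eqref{eq:extra} when $z_1\notin L$:
\[
\PP^*(F)\leq\tau^*(x,z_2)\,\tau^S(z_1,z_2,y)+2\,\tau^*(x,z_1,z_2)\,\tau^S(z_2,y).
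\]
By \eqref{eq:cut} and \eqref{eq:two},
\begin{align*}
\E[\tau^*(x,z_2);z_2\notin K_0]&=\tau(x,z_1,z_2),\\
\E[\tau^*(x,z_1,z_2);z_2\notin K_0]&\leq2\,\tau(x,z_1)\tau(z_1,z_2).
\end{align*}
Therefore
\[
I_1\leq\tau(x,z_1,z_2)\tau^S(z_1,z_2,y)+4\,\tau(x,z_1)\tau(z_1,z_2)\tau^S(z_2,y).
\]
By \eqref{eq:Gl} and the inequality of arithmetic and geometric means, the first term is at most $4\tau(z_1,z_2)(\tau(x,z_1)\tau^S(z_2,y)+\tau(x,z_2)\tau^S(z_1,y))$. Adding the bound for $I_2$ finishes the proof.
\end{proof}

\begin{proposition}\label{propThree}
Let
\[
R_z(x,w;y)=\E\big[\mu_{wx}(z);\ z\in\cC'(y),\ \cC'(y)\text{ cuts }x\text{ from }w\big].
\]
Then $\tau(x,z)\tau(y,z)\tau(w,z)\leq R_z(x,w;y)+R_z(x,y;w)$.
\end{proposition}

\begin{proof}
Let $A_1$ and $A_2$ be the clusters of $z$ in two further independent configurations. The left side is $\PP(x\lr z,\ y\in A_1,\ w\in A_2)$. Put $K=\cC^{A_1\cup A_2}(x)$. For some $i$, either $x\in A_i$, or an open edge joins $K$ to a vertex of $A_i\cap\cC^K(z)$. It suffices to show that the case $i=1$ has probability at most $R_z(x,w;y)$. We condition on $A_1\ni y$.

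If $x\in A_1$, the conditional probability is $\tau(x,z)\tau(w,z)=\E\mu_{wx}(z)$, and $A_1$ cuts $x$ from $w$ whenever $\mu_{wx}(z)>0$.

If $x\notin A_1$, let $K_0=\cC^{A_1}(x)$, and let $T$ be the set of vertices outside $K_0$ joined to it by an open edge. By Lemma~\ref{lemDec}, the conditional probability is at most
\[
\E[\tau^{K_0}(w,z);\ z\lr T\text{ off }K_0].
\]
Given $K_0$ and $T$, apply \eqref{eq:set} in the graph with $K_0$ deleted, with $w$ in place of $x$. Let $U$ be an independent cluster of $z$ in that graph, and let $K_w=\cC^{K_0\cup U}(w)$. The last display becomes the probability that
\[
w\lr T\text{ off }K_0,\qquad K_w\cap T=\emptyset,\qquad z\lr T\text{ off }K_0\cup K_w.
\]
On this event $A_1$ cuts $x$ from $w$. Also $K_w=\cC^U(w)$, as no open edge joins $K_w$ to $K_0$. So $(\omega,U)$ satisfies $J(w,z,x)$. This remains true when $U$ is enlarged to an independent cluster of $z$ in the whole graph.
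\end{proof}

\section{Cluster volumes and heavy sets}\label{secHeavy}

From here until Section~\ref{secEnd} we fix $d\geq3$, $0<a<2$, $\Gamma\geq2$ and an integer $N\geq1$, and assume that
\begin{align}
\tau(x,y)&\leq C_0\langle x-y\rangle^{-a}&&\text{for all }x,y,\label{eq:U}\\
\sum_{x\in B(n)}\tau(0,x)&\geq n^{d-a}/\Gamma&&\text{for }1\leq n\leq N.\label{eq:L}
\end{align}
The constants $c,C$ may depend on $d$, $a$ and $C_0$, but not on $\Gamma$ or $N$. Exponents denoted by $b$ or $b_i$ depend only on $d$ and $a$, and stay bounded when $a$ ranges over a compact subset of $(0,2)$. The value of $b$ may change from line to line. Note that $3a/2<d$ and $\delta>2$. By \eqref{eq:U}, FKG and the uniqueness of the infinite cluster, all critical clusters are finite.

\subsection{Volume bounds}

We begin with a converse to the tree-graph inequality of \cite{AN}.

\begin{lemma}\label{lemTree}
On any finite graph, put $\chi(z)=\sum_x\tau(z,x)$ and $\psi(z)=\sum_x\tau(z,x)^{3/2}$. Then
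\[
\sum_{x,y,w}\tau(x,y,w)\geq\frac1{272}\sum_z\frac{\chi(z)^3}{\psi(z)}.
\]
\end{lemma}

\begin{proof}
Call the last sum $\Sigma$, and let $\Xi_{xyw}=\sum_{z\in\cC'(y)}\mu_{wx}(z)/\psi(z)$. By Proposition~\ref{propThree}, the Cauchy--Schwarz inequality and \eqref{eq:cut},
\[
\Sigma^2\leq\Big(2\sum_{x,y,w}\E[\Xi_{xyw};\,\cC'(y)\text{ cuts }x\text{ from }w]\Big)^2\leq4\sum_{x,y,w}\tau(x,y,w)\sum_{x,y,w}\E\,\Xi_{xyw}^2.
\]
Proposition~\ref{propKac} and \eqref{eq:Gl} give
\begin{align*}
\sum_{x,w}\E[\mu_{wx}(z_1)\mu_{wx}(z_2)]&\leq24\,\tau(z_1,z_2)\chi(z_1)\chi(z_2),\\
\sum_y\tau(y,z_1,z_2)&\leq\big(8\,\tau(z_1,z_2)\chi(z_1)\chi(z_2)\big)^{1/2}.
\end{align*}
Hence, with $g=\chi^{3/2}/\psi$,
\[
\sum_{x,y,w}\E\,\Xi_{xyw}^2\leq24\sqrt8\sum_{z_1,z_2}g(z_1)g(z_2)\tau(z_1,z_2)^{3/2}\leq24\sqrt8\sum_zg(z)^2\psi(z)=24\sqrt8\,\Sigma.\qedhere
\]
\end{proof}

\begin{lemma}\label{lemVol}
For all $h,k>0$,
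\begin{equation}\label{eq:vol}
\chi_h\leq Ch^{-1+1/\delta},\qquad M(h)\leq Ch^{1/\delta},\qquad\PP(|\cC(0)|\geq k)\leq Ck^{-1/\delta}.
\end{equation}
Moreover, there is $\Gamma_1=C\Gamma^2\geq1$ such that, for $1\leq r\leq N$,
\begin{equation}\label{eq:knot}
\PP\big(|\cC(0)\cap B(r)|\geq r^D/\Gamma_1\big)\geq4r^{-a/2}/\Gamma_1.
\end{equation}
\end{lemma}

\begin{proof}
In any finite subgraph of $\Z^d$, \eqref{eq:U} gives $\psi(z)\leq C\ell^{d-3a/2}+C\ell^{-a/2}\chi(z)$ for all $\ell\geq1$. Taking $\ell^{d-a}=\chi(z)$, we find that $\chi(z)^3/\psi(z)\geq c\chi(z)^{1+\nu}$, where $\nu=D/(d-a)=\delta/(\delta-1)$.

Apply Lemma~\ref{lemTree} to $B(n)\setminus\mathcal G$, average over $\mathcal G$ and use Jensen's inequality. Dividing by $|B(n)|$ and letting $n\to\infty$ gives
\[
-\frac{d\chi_h}{dh}=\E|\cC(0)\setminus\mathcal G|^2\geq c\chi_h^{1+\nu}.
\]
So $\chi_h^{-\nu}\geq ch$, which is the first bound in \eqref{eq:vol}. The second follows by integration, and the third by taking $h=1/k$.

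Let $V=|\cC(0)\cap B(r)|$. By \eqref{eq:vol}, $\E[V;V<\varepsilon r^D]\leq C\varepsilon^{1/2}r^{d-a}$ for $\varepsilon\leq1$. With $\varepsilon=(2C\Gamma)^{-2}$, \eqref{eq:L} gives $\E[V;V\geq\varepsilon r^D]\geq r^{d-a}/(2\Gamma)$. By \eqref{eq:Gl} and \eqref{eq:U}, $\E V^2\leq Cr^{2d-3a/2}$. Now \eqref{eq:knot} follows from the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Heavy sets}

Put $s(r)=r^D/\Gamma_1$. A set is \emph{$r$-heavy} if it has at least $s(r)$ vertices in some box $B(z,r)$. An \emph{$r$-cell} is a box $B(v,2r)$ with $v\in r\Z^d$. Every box $B(z,r)$ lies in an $r$-cell.

Let $\cL(x;r,n)$ be the event that the configuration restricted to $B(x,3n)$ has a cluster which meets both $B(x,n)$ and $\partial B(x,3n)$ and is not $r$-heavy. Put $\varepsilon_0=(8d)^{-13^d}$ and
\[
\xi(r)=\min\{n\geq1:\PP(\cL(0;r,n))\leq\varepsilon_0\}.
\]
Thus $\xi(r)$ is the distance that a cluster can travel without becoming $r$-heavy. Every nonempty set is $1$-heavy, so $\xi(1)=1$.

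Also $\xi(r)<\infty$ for every $r$. To see this, explore the cluster of a vertex in concentric boxes whose radii increase by $2r+2$. If the cluster is still growing at some step, then with conditional probability at least $c(r)>0$ it acquires a fully open box of radius $r$ at the next. A union bound over the vertices of $B(n)$ shows that $\PP(\cL(0;r,n))\to0$.

Let $\kappa$ be the least positive integer such that $\xi(r)\leq\kappa r$ for all $r\leq N$. The following is the central estimate of the paper.

\begin{proposition}\label{propXi}
$\kappa\leq C\Gamma^b$.
\end{proposition}

We prove it in Section~\ref{secXi}. The next lemma does not depend on it.

\begin{lemma}\label{lemThin}
For all $r,n\geq1$,
\begin{equation}\label{eq:peierls}
\PP(\cL(0;r,n))\leq C2^{-n/\xi(r)}.
\end{equation}
For $40\leq n\leq n'$,
\begin{equation}\label{eq:thinarm}
\PP\big(0\lr\partial B(n'),\ |\cC(0)\cap B(n)|<s(r)\big)\leq C2^{-n/(40\xi(r))}\,\pi_{\lfloor n/2\rfloor}\,\pi(n,n').
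\end{equation}
For $1\leq r\leq N$,
\begin{equation}\label{eq:armkappa}
\pi_{\kappa r}\leq C\Gamma_1r^{-a/2}.
\end{equation}
\end{lemma}

\begin{proof}
Write $\xi=\xi(r)$. For \eqref{eq:peierls} we may assume that $n\geq4\xi$. Call $v\in\Z^d$ bad if $\cL(\xi v;r,\xi)$ occurs. These events are independent for sites at mutual distance greater than $6$. A cluster realizing $\cL(0;r,n)$ contains a path in $B(2n)$ from $B(n)$ to $\partial B(2n)$. No subset of this cluster is $r$-heavy, so $\lfloor y/\xi\rfloor$ is bad for every $y$ on the path. This yields a self-avoiding path of bad sites with at least $n/\xi-1$ steps, starting in $B(n/\xi+1)$. Such a path with $j$ steps and a given starting point exists with probability at most $(2d)^j\varepsilon_0^{j/13^d}=4^{-j}$. This proves \eqref{eq:peierls}.

Let $m=\lfloor n/20\rfloor$. On the event in \eqref{eq:thinarm}, $\cL(x;r,m)$ occurs for some $x\in m\Z^d$ within distance $m$ of $\partial B(\lfloor3n/4\rfloor)$. There are boundedly many such $x$, and $B(x,3m)\subset Ann(n/2,n)$ for each of them. So \eqref{eq:thinarm} follows from \eqref{eq:peierls} and independence.

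Finally, use \eqref{eq:thinarm} with $n=n'=\kappa r$ and with $\lfloor r/k\rfloor$ in place of $r$, where $k$ is a large constant. Together with \eqref{eq:vol}, this gives
\[
\pi_{\kappa r}\leq C\Gamma_1r^{-a/2}+\tfrac18\pi_{\kappa\lfloor r/2\rfloor},\qquad k\leq r\leq N,
\]
and \eqref{eq:armkappa} follows by induction.
\end{proof}

\section{Continuation of heavy clusters}\label{secCont}

Fix integers $1\leq r\leq R$, and let
\[
u=(r/R)^{a/2},\qquad \cH_z=\{|\cC(z)\cap B(z,R)|\geq s(R)\}.
\]
For an $r$-cell $B$, let $B^+$ be the concentric box of radius $3R$.

\begin{proposition}\label{propCont}
There is a constant $\lambda_0$ such that the following holds whenever $\lambda\geq\max(\lambda_0,\Gamma_1)$ and $R\leq e^\lambda r$. Consider percolation on a finite subgraph $G$ of $\Z^d$, and let $\cK$ be the cluster of a vertex set $X$. Let $\cB$ be a family of at most $e^\lambda$ $r$-cells such that, for each $B\in\cB$,
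\begin{enumerate}
\item[(i)] $\PP(z\in\cK)\leq\lambda r^{-a/2}$ for all $z\in B$;
\item[(ii)] $\PP(\cH_z)\geq\lambda^{-1}R^{-a/2}$ for all but at most $\lambda^{-7}r^d$ vertices $z\in B$.
\end{enumerate}
Let $p$ be the probability that $|\cK\cap B|\geq s(r)$ for some $B\in\cB$. Let $\cH$ be the event that $\cK\cap B^+$ is $R$-heavy for some $B\in\cB$. Then
\[
\PP(\cH)\geq\lambda^{-38}\,u\,(p^2-e^{-2\lambda}).
\]
\end{proposition}

The cell in which $\cK$ is heavy is random, and the point is that we lose only a power of the logarithm of the number of cells. Gluing at a random location is also the difficulty isolated in \cite{KNitzan}.

\begin{proof}
We may assume that $p\geq e^{-\lambda}$. Note that $u\geq e^{-\lambda}$. We take $\lambda_0$ large without further mention.

Explore $\cK$ as follows. Put $\cK_0=\emptyset$ and $\cK_1=X$. At each step $t\geq2$, reveal an unrevealed edge with an endpoint in $\cK_{t-1}$, if there is one. If it is open, add its endpoints to obtain $\cK_t$. Let $(\cF_t)$ be the resulting filtration, and put $Y_t(z)=\PP(z\in\cK\mid\cF_t)$. Let $\theta_t(z)$ be the conditional probability, given $\cF_t$, that $\cH_z$ occurs off $\cK_t$.

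\medskip
\textit{Step 1: Fluctuations of the volume.} If $z,z'\in\cK$ are not connected off $\cK_t$, they are joined to $\cK_t$ by edge-disjoint paths. By the BK inequality,
\[
\PP(z,z'\in\cK\mid\cF_t)\leq Y_t(z)Y_t(z')+C_0\langle z-z'\rangle^{-a}.
\]
So for any $\cF_t$-measurable subset $O$ of a box of radius $n$,
\begin{equation}\label{eq:var}
\mathrm{Var}(|\cK\cap O|\mid\cF_t)\leq C|O|\,n^{d-a}.
\end{equation}

If $\E|\cK\cap B^+|\geq\lambda R^D$ for some $B\in\cB$, then \eqref{eq:var} and Chebyshev's inequality give $\PP(\cH)\geq1/2$, and we are done. Assume the contrary. By (i) we also have $\E|\cK\cap B|\leq C\lambda r^D$. Apply Lemma~\ref{lemJN} to the conditional expectations of $|\cK\cap B|$ and $|\cK\cap B^+|$, with $v=Cr^D$ and $v=CR^D$ respectively, and sum over $\cB$. This gives
\begin{align}
\E\Big[\max_{B\in\cB}|\cK\cap B|;\,\cH\Big]&\leq r^D\big(\lambda^3\PP(\cH)+e^{-\lambda^2}\big),\label{eq:maxr}\\
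\E\Big[\max_{B\in\cB}|\cK\cap B^+|;\,\cH\Big]&\leq R^D\big(\lambda^3\PP(\cH)+e^{-\lambda^2}\big).\label{eq:maxR}
\end{align}

\medskip
\textit{Step 2: Ripe cells.} Let $\varepsilon=\lambda^{-3}$ and
\[
E_t(B)=\{z\in B:\ \varepsilon r^{-a/2}\leq Y_t(z)\leq\varepsilon^{-2}r^{-a/2}\}.
\]
Call $B$ \emph{ripe} at time $t$ if $|E_t(B)|\geq\varepsilon^2r^d$. Let $\sigma$ be the first time $t\geq1$ at which some cell of $\cB$ is ripe. If $\sigma<\infty$, let $\hat B$ be the first such cell in a fixed order. We claim that
\begin{equation}\label{eq:ripe}
\PP(\sigma<\infty)\geq3p/4.
\end{equation}

We may assume that no cell is ripe at time $1$. Fix $B\in\cB$, and let $M_t=\sum_{z\in B}Y_t(z)$. By (i), $M_0=M_1\leq C\varepsilon r^D$. Suppose that $t<\sigma$ and $M_t<s(r)$. Then $O=\{z\in B:Y_t(z)\geq\varepsilon r^{-a/2}\}$ has at most $2\varepsilon^2r^d$ vertices. The conditional mean of $|\cK\cap(B\setminus O)|$ is at most $C\varepsilon r^D$. With \eqref{eq:var}, this gives
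\[
\E\big[\,\big||\cK\cap B|-M_t\big|\ \big|\ \cF_t\big]\leq C\varepsilon r^D.
\]
Apply Lemma~\ref{lemJN}, stopping at time $\sigma$ or when $M_t$ reaches $s(r)$. Since $s(r)\geq r^D/\lambda$,
\[
\PP(\sigma=\infty,\ |\cK\cap B|\geq s(r))\leq2e^{-c\lambda^2}.
\]
Summing over $\cB$ proves \eqref{eq:ripe}.

\medskip
\textit{Step 3: The cost of choosing the cell.} Let $F_t(B)=\PP(\sigma<\infty,\hat B=B\mid\cF_t)$. Doob's inequality gives $\PP(\max_tF_t(B)\geq y)\leq F_0(B)/y$. Since $\sum_BF_0(B)\leq1$,
\[
\E\sum_{B\in\cB}\max_tF_t(B)\leq\sum_{B\in\cB}F_0(B)\Big(1+\ln\frac1{F_0(B)}\Big)\leq2+\lambda.
\]
Put $\Lambda=4(2+\lambda)/p$, and let $\sigma'$ be the first $t$ with $\sum_B\max_{t'\leq t}F_{t'}(B)>\Lambda$. Then $\PP(\sigma'<\infty)\leq p/4$, and so $\PP(\sigma<\sigma')\geq p/2$.

On $\{\sigma<\sigma'\}$, let
\[
Z=\{z\in E_\sigma(\hat B):\ \theta_\sigma(z)\geq R^{-a/2}/(2\lambda)\}.
\]
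Split $\{\sigma<\sigma'\}$ into the event $\mathcal E_1$ on which $|Z|<\varepsilon^2r^d/4$ and the remaining event $\mathcal E_2$. One of them has probability at least $p/4$.

\medskip
\textit{Step 4: The case $\PP(\mathcal E_1)\geq p/4$.} Here the explored set blocks large clusters in much of $\hat B$. We show that it must have had a comparable chance of joining one.

By (ii), on $\mathcal E_1$ at least $\varepsilon^2r^d/2$ vertices of $\hat B$ have $\theta_0(z)-\theta_\sigma(z)\geq R^{-a/2}/(2\lambda)$. Since $\theta_t(z)$ is non-increasing in $t$,
\begin{equation}\label{eq:erosion}
\frac{p\,\varepsilon^2r^dR^{-a/2}}{16\lambda}\leq\sum_{B\in\cB}\sum_{z\in B}\sum_{t\geq1}\E\big[(\theta_{t-1}(z)-\theta_t(z))F_t(B);\ t<\sigma'\big].
\end{equation}
Let $D_t(z)$ be the event that $\cH_z$ occurs off $\cK_{t-1}$ but not off $\cK_t$. Every edge revealed by time $t$ touches $\cK_{t-1}$, so
\[
\PP(D_t(z)\mid\cF_t)=\theta_{t-1}(z)-\theta_t(z).
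\]
For fixed $z$ the events $D_t(z)$ are disjoint, and each implies both $z\in\cK$ and $\cH$. The right side of \eqref{eq:erosion} is therefore at most
\[
\E\Big[\sum_{B\in\cB}|\cK\cap B|\max_{t<\sigma'}F_t(B);\,\cH\Big]\leq\Lambda\,\E\Big[\max_{B\in\cB}|\cK\cap B|;\,\cH\Big].
\]
As $r^dR^{-a/2}=ur^D$, inequality \eqref{eq:maxr} yields $\PP(\cH)\geq\lambda^{-12}up^2$.

\medskip
\textit{Step 5: The case $\PP(\mathcal E_2)\geq p/4$.} Here we attach a large cluster by switching. Condition on $\cF_\sigma$ on the event $\mathcal E_2$. Delete the revealed edges, and contract $\cK_\sigma$ to a single vertex $x$. Write $\E^*$ and $\tau^*$ for the resulting percolation. Then $\tau^*(x,z)=Y_\sigma(z)$. By the BK inequality, for $z\in Z$,
\[
\sum_{z'\in Z}\tau^*(z,z')\leq\sum_{z'\in Z}\big(C_0\langle z-z'\rangle^{-a}+Y_\sigma(z)Y_\sigma(z')\big)\leq C\varepsilon^{-4}r^{d-a}.
\]
For $y\in\hat B^+\setminus\cK_\sigma$, put $W_y=\sum_{z\in Z}\mu^{\{x\}}_{xy}(z)$. By Proposition~\ref{propKac},
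\[
\sum_y\E^*W_y^2\leq C\varepsilon^{-6}|Z|\,r^{-a/2}\,r^{d-a}R^{d-a}.
\]
For the first moment, apply \eqref{eq:first} to the family of graphs in which the cluster of $z$ off $x$ contains $y$ and has at least $s(R)$ vertices in $B(z,R)$. If $x\lr z$ and $L$ is in this family, then $\cH$ occurs. Summing over $y$,
\[
\sum_y\E^*[W_y;\cH]\geq\sum_{z\in Z}Y_\sigma(z)\,s(R)\,\theta_\sigma(z)\geq\frac{\varepsilon|Z|\,r^{-a/2}R^{d-a}}{2\lambda^2}.
\]
Since $W_y=0$ unless $y\in\cK$, the Cauchy--Schwarz inequality gives
\[
\E^*[\,|\cK\cap\hat B^+|;\cH]\geq c\varepsilon^8\lambda^{-4}|Z|\,r^{a/2-d}R^{d-a}\geq c\lambda^{-34}uR^D.
\]
Averaging over $\mathcal E_2$ and using \eqref{eq:maxR}, we get $\PP(\cH)\geq\lambda^{-38}up$.
\end{proof}

\section{Proof of Proposition~\ref{propXi}}\label{secXi}

Let
\[
\lambda=\lceil\lambda_1+\Gamma_1^2+(\ln\kappa)^2\rceil,
\]
where the constant $\lambda_1\geq\lambda_0$ is chosen large after all the exponents below have been fixed. Any two lengths in this section have ratio at most $\lambda^b\kappa^2\leq\lambda^be^{2\sqrt\lambda}$. Hence all our families of cells have at most $e^\lambda$ members, and a union bound over them of terms of size $C2^{-\lambda}$ is at most $2^{-\lambda/2}$.

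Fix $R\leq N$. We will show that
\begin{equation}\label{eq:contract}
\xi(R)\leq\lambda^b\kappa^{1-(1-a/2)^2}R.
\end{equation}
Taking the maximum over $R$ then gives $\kappa^{(1-a/2)^2}\leq2\lambda^b$. By the definition of $\lambda$, this implies the proposition.

We use the following observation twice. Let $r\leq R$ and $w\geq\max(2R,\lambda\xi(r))$. Suppose that a cluster crosses $Ann(m,m+20w)$. It passes within distance $w$ of some $x\in w\Z^d$ with $m+9w\leq|x|\leq m+11w$. By \eqref{eq:peierls}, outside an event of probability at most $2^{-\lambda/2}$, none of the events $\cL(x;r,w)$ for such $x$ occurs. In that case
\begin{equation}\label{eq:obs}
\text{the cluster has at least $s(r)$ vertices in an $r$-cell within }Ann(m+2w,m+18w).
\end{equation}

\medskip
\textit{Step 1: Heavy clusters do not reach far.} We show that, if $b_1$ is large and $W=\lceil\lambda^{b_1}\kappa^{a/2}R\rceil$, then
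\begin{equation}\label{eq:confined}
\PP(\cH_0\text{ occurs within }B(W))\geq\vartheta,\qquad\text{where }\vartheta=R^{-a/2}/\Gamma_1.
\end{equation}

Suppose not. By \eqref{eq:knot}, the event $\cH_0\cap\{0\lr\partial B(W)\}$ has probability at least $\vartheta$. Let $k=\lceil\lambda^{-4}R^{a/2}\rceil$, and translate this event to $k$ independent uniform points of $B(R)$. If two of the translates occur, then the two points are connected, or they lie in disjoint clusters with at least $s(R)$ vertices each. By \eqref{eq:U}, \eqref{eq:vol} and the BK inequality, this has probability at most $\lambda^2R^{-a}$. By Bonferroni's inequality, there is a deterministic set $X\subset B(R)$ with $|X|\leq k$ and
\[
\PP(X\lr\partial B(W-R))\geq kR^{-a/2}/(2\lambda).
\]

Introduce the ghost field with $h=\lambda^{-11\delta}R^{-D}$. By \eqref{eq:vol}, $M(h)\leq\lambda^{-10}R^{-a/2}$. Therefore
\begin{equation}\label{eq:far}
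\PP\big(X\lr\partial B(W-R),\ \cC(X)\text{ is unmarked}\big)\geq kR^{-a/2}/(4\lambda)\geq\lambda^{-5}/4.
\end{equation}
Put $\cK=\cC(X)\setminus\mathcal G$. Given $\mathcal G$, this is the cluster of $X\setminus\mathcal G$ in percolation on $\Z^d\setminus\mathcal G$. By \eqref{eq:vol},
\begin{equation}\label{eq:total}
\E|\cK|\leq k\chi_h\leq\lambda^bR^D.
\end{equation}

Call a vertex $z$ \emph{clear} if $\cH_z$ has probability at least $2\vartheta$ for percolation on $\Z^d\setminus\mathcal G$. That probability is at most $\PP(\cH_z)$, and its mean is at least $\PP(\cH_z)-M(h)$. Since $\PP(\cH_z)\geq4\vartheta$, the vertex $z$ fails to be clear with probability at most $M(h)/(2\vartheta)\leq\lambda^{-9}$.

Let $r=\lceil R/\kappa\rceil$ and $w=2\lambda R$. Either $r=1$ or $\kappa r\leq2R$, so $w\geq\lambda\xi(r)$. Call an $r$-cell clear if all but at most $\lambda^{-7}r^d$ of its vertices are clear. A given cell is clear with probability at least $1/2$. This event is decreasing in $\mathcal G$, so the same bound holds conditionally on any unmarked value of $\cC(X)$.

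Let $U_j=Ann(20jw,20(j+1)w)$, where $j\geq1$ and $U_j\subset B(W-R)$. Let $\cB_j$ be the family of clear cells $B$ with $B^+\subset U_j$. By \eqref{eq:far}, \eqref{eq:obs} and the last paragraph,
\[
\PP(|\cK\cap B|\geq s(r)\text{ for some }B\in\cB_j)\geq\lambda^{-6}.
\]
Given $\mathcal G$, apply Proposition~\ref{propCont} to $\cB_j$ in a finite subgraph of $\Z^d\setminus\mathcal G$. We take this subgraph so large that the finitely many probabilities in (ii), and the probability $p$, are at least half their values in $\Z^d\setminus\mathcal G$. Then (ii) holds. Condition (i) holds because $\sum_{x\in X}\tau(x,z)\leq CkR^{-a}\leq\lambda r^{-a/2}$ for $z\in U_j$. Since $u\geq\kappa^{-a/2}$, averaging over $\mathcal G$ with Jensen's inequality gives
\[
\E|\cK\cap U_j|\geq\lambda^{-51}\kappa^{-a/2}s(R)\geq\lambda^{-52}\kappa^{-a/2}R^D.
\]
There are at least $W/(40w)$ such annuli, and they are disjoint. For large $b_1$ this contradicts \eqref{eq:total}, and \eqref{eq:confined} follows.

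\medskip
\textit{Step 2: Each annulus gives a chance to become $R$-heavy.} From now on let $r=\lceil R/\kappa^{1-a/2}\rceil$. Either $r=1$ or $\kappa r\leq2\kappa^{a/2}R$. In both cases $W\geq\lambda\xi(r)$, and $\pi_W\leq\lambda r^{-a/2}$ by \eqref{eq:armkappa}.

Let $H_m$ be the cluster of the origin within $B(m)$. Let $\mathcal A_m$ be the event that $H_m$ meets $\partial B(m)$ and is not $R$-heavy. These events decrease with $m$. Put
\[
\gamma=\lambda^{-39}\kappa^{-(1-a/2)a/2},\qquad \ell=\lceil\lambda/\gamma\rceil+1,\qquad n=20\ell W.
\]
We claim that, for $m\leq n$,
\begin{equation}\label{eq:hazard}
\PP(\mathcal A_{m+20W}\mid H_m)\leq1-\gamma.
\end{equation}

Given $H_m$, let $G$ be the graph $B(m+20W)$ with those edges of $B(m)$ that touch $H_m$ removed. Let $\cK$ be the cluster of $X=H_m\cap\partial B(m)$ in $G$, so that $H_{m+20W}=H_m\cup\cK$. If $\cK$ reaches $\partial B(m+20W)$ with probability less than $1/2$, then \eqref{eq:hazard} is clear. Otherwise let $\cB$ be the family of $r$-cells within $Ann(m+2W,m+18W)$. For $z$ in such a cell, the box $B(z,W)$ and all its edges lie in $G$, and this box is disjoint from $X$. So (i) follows from the bound on $\pi_W$, and (ii) from \eqref{eq:confined}. By \eqref{eq:obs}, $p\geq1/4$. Proposition~\ref{propCont} shows that $\cK$ is $R$-heavy with probability at least $\gamma$, which proves \eqref{eq:hazard}.

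\medskip
\textit{Step 3: A union bound over clusters.} Suppose that $\cL(0;R,n)$ is realized by a cluster $H$. Outside an event of probability at most $2^{-\lambda/2}$, none of the events $\cL(x;r,W)$ with $x\in W\Z^d\cap B(2n)$ occurs. In that case $H$ has a connected subgraph with at least $s(r)$ vertices, contained in a box of radius $3W$ that meets $B(n)$. For each vertex $y$ of this subgraph we have $y\in B(2n)$, and the translate to $y$ of the event
\[
\{|H_{20W}|\geq s(r)\}\cap\mathcal A_n
\]
occurs. By \eqref{eq:vol} and \eqref{eq:hazard}, this event has probability at most $Cs(r)^{-1/\delta}(1-\gamma)^{\ell-1}$. Since $D(1+1/\delta)=d$, Markov's inequality gives
\[
\PP(\cL(0;R,n))\leq2^{-\lambda/2}+C\Gamma_1^2(n/r)^de^{-\lambda}\leq\varepsilon_0.
\]
Hence $\xi(R)\leq n\leq\lambda^b\kappa^{a/2+(1-a/2)a/2}R$. This is \eqref{eq:contract}.\qed

\section{Proof of Theorems~\ref{thmArm}--\ref{thmExp}}\label{secEnd}

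Under \eqref{eq:hyp}, the bounds \eqref{eq:U} and \eqref{eq:L} hold for all $N$ with the same $\Gamma$. By Proposition~\ref{propXi}, there is then an integer constant $\kappa$ such that $\xi(r)\leq\kappa r$ for all $r$.

\subsection{Proof of Theorem~\ref{thmArm}}

The upper bound on $\pi_n$ is \eqref{eq:armkappa}. The lower bound holds because $\tau(0,x)\leq\pi_n^2$ when $|x|=2n+1$. The lower bound on $\pi(m,n)$ then follows from $\pi_n\leq\pi_m\,\pi(m,n)$.

Let $k$ be a large constant, put $\ell=k\kappa m$, and suppose that $n\geq12\ell$. If $B(m)\lr\partial B(n)$ and $\cL(0;m,\ell)$ does not occur, then at least $s(m)$ vertices of $B(3\ell)$ are connected to $\partial B(n)$. By Markov's inequality, \eqref{eq:peierls} and independence,
\[
\pi(m,n)\leq\frac{|B(3\ell)|\,\pi_{\lfloor n/2\rfloor}}{s(m)}+C2^{-k}\pi(3\ell,n)\leq Ck^d(m/n)^{a/2}+C2^{-k}\pi(3k\kappa m,n).
\]
Choose $k$ so that $C2^{-k}(3k\kappa)^{a/2}\leq1/2$. The upper bound follows by downward induction on $m$, the case $n<12\ell$ being trivial.\qed

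\subsection{Proof of Theorem~\ref{thmCross} and Corollary~\ref{corInv}}

By Theorem~\ref{thmArm} there is an integer $\ell$ with $\pi(m,\ell m)\leq1/2$ for all $m$. For $n\geq2\ell$, put $m=\lfloor n/(2\ell)\rfloor$. Cover $B(n)$, or the face $\{0\}\times[0,kn]^{d-1}$, by boxes $B(x,m)$ centred in it, their number being bounded in terms of $d$, $k$ and $\ell$. By the FKG inequality, with probability bounded below, no $B(x,m)$ is connected to $\partial B(x,\ell m)$. On this event there is no crossing. For $n<2\ell$ it is enough to close a bounded number of edges.

The first part of the corollary follows from the BK inequality. For the second, the events $\{B(2^j)\not\lr\partial B(2^{j+1})\}$ are independent and have probability at least $c$. Each forces every path across the corresponding annulus to use an edge of weight greater than $p_c$. The law of large numbers finishes the proof.\qed

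\subsection{Proof of Theorem~\ref{thmVol}}

By \eqref{eq:vol} and \eqref{eq:knot}, $\PP(|\cC(0)|\geq k)\asymp k^{-1/\delta}$ for $k\geq1$. Since $n^d\pi_n\asymp n^D$, this gives the first statement.

For $3\leq|x|\leq n$, independence and Theorem~\ref{thmArm} give
\[
\PP(0\lr x,\ 0\lr\partial B(n'))\leq\pi_{\lfloor|x|/3\rfloor}^2\;\pi(\min(2|x|,n'),n')\leq C|x|^{-a/2}\pi_{n'}.
\]
Summing over $x$ proves the bound on the mean.

For the last bound we may assume that $\varepsilon n^D\geq1$, as otherwise the event is empty. By increasing $C$ we may also assume that $n\geq40$. The least $r$ with $s(r)>\varepsilon n^D$ satisfies $r\leq C\varepsilon^{1/D}n$. Apply \eqref{eq:thinarm} with this $r$, and note that $\pi_{\lfloor n/2\rfloor}\pi(n,n')\leq C\pi_{n'}$.\qed

\subsection{Proof of Theorem~\ref{thmExp}}

At criticality, $\sum_{x\in\partial B(n)}\tau(0,x)$ is bounded below uniformly in $n$ \cite{Hammersley}. So $a\leq d-1$, and in all cases $a\leq2$. The lower bound on $\pi_n$ again follows from $\tau(0,x)\leq\pi_n^2$.

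Let $a'=a-\varepsilon$ with $\varepsilon>0$ small, and let $\delta'$ be the corresponding value of $\delta$. Then \eqref{eq:U} holds with exponent $a'$. For large $N$, so does \eqref{eq:L}, with $\Gamma=N^{3\varepsilon}$. We apply \eqref{eq:vol}, and \eqref{eq:knot} with $r=N$. Letting $\varepsilon\to0$ gives the statement about $|\cC(0)|$.

Suppose that $a<2$. Proposition~\ref{propXi} and \eqref{eq:armkappa} give $\pi_N\leq CN^{-a'/2+b\varepsilon}$, where $b$ stays bounded as $\varepsilon\to0$. This is the required upper bound.

There remains the case $d=3$, $a=2$. Here the argument of \cite{KNAO} suffices. Let $f(n)$ be the supremum, over subgraphs of $\Z^3$, of the probability that the cluster of the origin has intrinsic radius at least $n$. Then $\pi_n\leq f(n)$. A cluster with at most $k$ vertices and radius at least $3n$ has an intrinsic sphere of radius between $n$ and $2n$ with at most $k/n$ vertices. Exploring up to the first such sphere gives
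\[
f(3n)\leq\frac kn f(n)^2+Ck^{-1/\delta'}.
\]
Put $\beta=1/(\delta'-1)<1$. If $f(n)\leq C_1n^{-\beta}$, take $k=C_1^{-3/2}n^{1+\beta}$. Then $f(3n)\leq(C_1^{1/2}+CC_1^{3/4})n^{-\beta}\leq C_1(3n)^{-\beta}$, provided that $C_1$ is large. By induction along powers of $3$ and monotonicity, $\pi_n\leq Cn^{-\beta}$. Since $\beta\to1=a/2$ as $\varepsilon\to0$, the proof is complete.\qed

\end{document}
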